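\documentclass[12pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\Large Quasi-invariance of fractional Gaussian fields by the nonlinear\\ wave equation in the full range of regularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
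Let $\mu_s$ be the Gaussian measure with Cameron--Martin space $H^{s+1}\times H^s(\T^d)$. For $d\le 3$ and any smooth nonlinearity, we prove that $\mu_s$ is quasi-invariant under the nonlinear wave equation, for as long as solutions exist, whenever $s>\frac d2-1$. This is the whole range in which the random field is a function. For the defocusing cubic equation on $\T^3$ the result is global in time for all $s>\frac12$, where Sosoe, Trenberth and Xian required $s>\frac52$. The proof bounds a relative entropy by combining the Gaussian Poincar\'e inequality with the symplectic structure of the linearized flow. We also show that the restriction on the dimension is sharp: for $d\ge4$ and $s>d$, the transported measure is singular.
\end{abstract}

\section{Introduction}
\subsection{Statement of results}
Let $\T^d=(\R/2\pi\Z)^d$, with Lebesgue measure normalized to have mass one. We study real solutions of
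\begin{equation}\label{NLW}
\begin{cases}
\partial_t^2u-\Delta u+\cN(u)=0,\\
(u,\partial_tu)|_{t=0}=\xi,
\end{cases}
\end{equation}
where $\cN\in C^\infty(\R)$. The main example is $\cN(u)=u^k$ with $k$ odd. We write $\vec u=(u,\partial_tu)$, $\vec H^\sigma=H^\sigma(\T^d)\times H^{\sigma-1}(\T^d)$ and $\jb n=(1+|n|^2)^{1/2}$. The measure $\mu_s$ is the law of
\begin{equation}\label{series}
\xi=\Big(\sum_{n\in\Z^d}\frac{g_n}{\jb n^{s+1}}e^{in\cdot x},\ \sum_{n\in\Z^d}\frac{g_n'}{\jb n^{s}}e^{in\cdot x}\Big).
\end{equation}
Here $g_n,g_n'$ are standard complex Gaussians (real for $n=0$), independent apart from the relations $g_{-n}=\overline{g_n}$ and $g'_{-n}=\overline{g'_n}$. Almost surely, $\xi\in\vec H^\sigma$ exactly when
\[
\sigma<\alpha:=s+1-\tfrac d2 .
\]

Since $\cN$ is arbitrary, solutions may blow up. For $t\in\R$, let $I_t$ be the closed interval with endpoints $0$ and $t$. Let $\Omega_t$ be the set of $\xi\in\vec H^0$ for which the Duhamel form of \eqref{NLW} has a solution with
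\[
\vec u\in C(I_t;\vec H^0),\qquad u\in L^\infty(I_t\times\T^d).
\]
This solution is unique, $\Omega_t$ is a Borel set, and $\Phi_t\xi:=\vec u(t)$ is a bijection from $\Omega_t$ onto $\Omega_{-t}$ (see the end of Section \ref{sec:outline}).

\begin{theorem}\label{thm:main}
Let $d\le3$, $s>\frac d2-1$ and $\cN\in C^\infty(\R)$. Then $\mu_s$-almost every $\xi$ belongs to $\Omega_t$ for all sufficiently small $|t|$. For every $t\in\R$, the measures
\[
(\Phi_t)_*\big(\mu_s|_{\Omega_t}\big)\qquad\text{and}\qquad\mu_s|_{\Omega_{-t}}
\]
are mutually absolutely continuous.
\end{theorem}

The range of $s$ cannot be enlarged. For $s\le\frac d2-1$, the first series in \eqref{series} is almost surely not a function, and one has to pass to a renormalized equation; see \cite{OPT}.

Whenever solutions are almost surely global, Theorem \ref{thm:main} is quasi-invariance in the usual sense. The known globalization arguments give the following cases.

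\begin{theorem}\label{thm:global}
Let $\cN(u)=u^k$ with $k\ge3$ odd, and assume one of the following:
\[
d=2,\ s>\tfrac{k-3}{k-1};\qquad d=3,\ k=3,\ s>\tfrac12;\qquad d=3,\ k=5,\ s>1.
\]
Then for every $t\in\R$ we have $\mu_s(\Omega_t)=1$, and $(\Phi_t)_*\mu_s$ is equivalent to $\mu_s$.
\end{theorem}

We deduce Theorem \ref{thm:main} from a quantitative statement for Lipschitz nonlinearities, which covers the sine-Gordon equation for example. Recall that the relative entropy is $\Ent(\nu|\mu)=\int\log\frac{d\nu}{d\mu}\,d\nu$ if $\nu\ll\mu$, and $+\infty$ otherwise.

\begin{theorem}\label{thm:entropy}
Let $d\le3$ and $s>\frac d2-1$. Suppose that $\cN^{(j)}$ is bounded for every $j\ge1$, so that \eqref{NLW} defines a global flow $\Phi_t$ on $\vec H^0$. Then for every $T>0$,
\[
\sup_{|t|\le T}\Ent\big((\Phi_t)_*\mu_s\,\big|\,\mu_s\big)<\infty .
\]
\end{theorem}

These results fail from dimension four on, even for very regular data.

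\begin{theorem}\label{thm:singular}
Let $d\ge4$ and $s>d$, and let $\cN$ be a polynomial of degree at least two. For every $t\ne0$, the measures $(\Phi_t)_*(\mu_s|_{\Omega_t})$ and $\mu_s$ are mutually singular.
\end{theorem}

Two questions are not settled here. We do not prove almost sure global existence for the defocusing powers outside the ranges of Theorem \ref{thm:global}. By Theorem \ref{thm:main}, this is the only remaining obstacle to global quasi-invariance when $d\le3$. We also do not treat $s\le d$ when $d\ge4$.

\subsection{Motivation and previous literature}
Tzvetkov \cite{T} began the study of quasi-invariant Gaussian measures for Hamiltonian PDEs, in situations beyond the reach of Ramer's theorem \cite{Ra}. For the cubic wave equation and even integers $s$, quasi-invariance is due to Oh and Tzvetkov \cite{OT} on $\T^2$, and to Gunaratnam, Oh, Tzvetkov and Weber \cite{GOTW} on $\T^3$. Sosoe, Trenberth and Xian \cite{STX} obtained all real $s>\frac52$, for every odd $k$ on $\T^2$ and for $k=3,5$ on $\T^3$. They also proved a short-time result for higher powers, in the spirit of \cite{PTV}. Later, Forlano and Tolomeo \cite{FT} treated a stochastic damped cubic equation on $\T^2$ for all $s>0$, and observed that their estimates cover the deterministic cubic Klein--Gordon equation in the same range. To our knowledge, these are the best previous results. The table compares them with ours for $\cN(u)=u^k$.

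\begin{center}
\begin{tabular}{llll}
\toprule
 & previously & Theorem \ref{thm:main} & Theorem \ref{thm:global}\\
\midrule
$d=2$, $k=3$ & $s>0$ \cite{FT} (Klein--Gordon) & $s>0$ & $s>0$\\
$d=2$, $k\ge5$ & $s>5/2$ \cite{STX} & $s>0$ & $s>(k-3)/(k-1)$\\
$d=3$, $k=3$ & $s>5/2$ \cite{STX} & $s>1/2$ & $s>1/2$\\
$d=3$, $k=5$ & $s>5/2$ \cite{STX} & $s>1/2$ & $s>1$\\
$d=3$, $k\ge7$ & $s>3$, short times \cite{STX} & $s>1/2$ & \\
\bottomrule
\end{tabular}
\end{center}

In the negative direction, Coe and Tolomeo \cite{CT} found a regularity threshold for singularity under the Szeg\H{o} flow. Coe \cite{Coe} recently found a dimensional obstruction for nonlinear Schr\"odinger equations, and Theorem \ref{thm:singular} is a counterpart of this for waves.

\paragraph{This paper's contributions.}
The proofs in \cite{OT,GOTW,STX,FT} construct a weighted measure and estimate the time derivative of a renormalized energy. We use neither step.
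\begin{enumerate}
\item We estimate only the expected increment of the Cameron--Martin norm, which is a relative entropy. The Poincar\'e inequality bounds it in terms of the Jacobian of the flow. The divergent part of this bound cancels exactly, because the Jacobian is symplectic.
\item The Poincar\'e inequality is applied conditionally on the low frequencies. We control the conditional mean using translation invariance of the measure. No expansion of the nonlinearity is needed, so $\cN$ can be arbitrary.
\end{enumerate}
Several ingredients are borrowed. Finite-dimensional approximation and Liouville's theorem are used as in \cite{T}. Entropy bounds are a familiar route to absolute continuity for stochastic PDEs; see for instance \cite{MS}. Treating low frequencies as an independent background is an idea from \cite{Br1,DNY}, and Lemma \ref{lem:count} is a weighted variant of counting estimates in \cite{Br2}. The energy estimates in the appendix follow \cite{BT,OP1,SX}.

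\subsection{Outline of proof of Theorems \ref{thm:main} and \ref{thm:entropy}}\label{sec:outline}
The map $(u,v)\mapsto(u,-v)$ preserves $\mu_s$ and reverses time, so it suffices to consider $0<t\le T$. Put
\[
\Lambda=(1-\Delta)^{1/2},\qquad f(u)=\cN(u)-u,\qquad a=\tfrac1{\sqrt2}\big(\Lambda^{1/2}u+i\Lambda^{-1/2}\partial_tu\big).
\]
The equation becomes $(\partial_t^2+\Lambda^2)u+f(u)=0$, and $u=(2\Lambda)^{-1/2}(a+\bar a)$. Under $\mu_s$, the Fourier coefficients $a_n$, $n\in\Z^d$, are independent rotation-invariant complex Gaussians with
\[
\E|a_n|^2=\lambda_n^{-1},\qquad\lambda_n:=\jb n^{2s+1}.
\]

Assume the hypotheses of Theorem \ref{thm:entropy}. Fix an even function $\rho\in C_c^\infty(\{|x|<2\};[0,1])$ equal to $1$ near the origin. For $L\ge1$, let $\pi$ be the Fourier multiplier with symbol $\rho(n/L)$. It is bounded on $L^2$ and $L^\infty$ uniformly in $L$. Let $\Phi_t^L$ be the flow of
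\begin{equation}\label{gal}
(\partial_t^2+\Lambda^2)u+\pi f(\pi u)=0,\qquad\text{that is,}\qquad
\partial_ta=-i\Lambda a-i(2\Lambda)^{-1/2}\pi f(\pi u).
\end{equation}
The modes $|n|>2L$ rotate freely, which preserves their law. The modes $|n|\le2L$ form a closed finite-dimensional Hamiltonian system. \emph{From now on, $a$, $u$ and all sums over modes refer to this finite system whenever \eqref{gal} is considered, and constants are independent of $L$ and of $t\in(0,T]$.}

By Liouville's theorem, the density of $(\Phi_t^L)_*\mu_s$ with respect to $\mu_s$ at the point $a(t)$ is $\exp\sum_n\lambda_n(|a_n(t)|^2-|a_n(0)|^2)$. Hence
\begin{equation}\label{ent}
\Ent\big((\Phi^L_t)_*\mu_s\,\big|\,\mu_s\big)=\sum_n\big(\lambda_n\E|a_n(t)|^2-1\big).
\end{equation}
The Jacobian of the flow has entries
\[
A_{nm}=\frac{\partial a_n(t)}{\partial a_m(0)},\qquad B_{nm}=\frac{\partial a_n(t)}{\partial\overline{a_m(0)}} .
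\]
The Jacobian preserves the form $\im\sum_n\overline{h_n}h_n'$, and therefore so does its transpose. Test these two maps on a basis vector $h$ and on $h'=ih$. This gives
\begin{equation}\label{sympl}
\sum_n\big(|A_{nm}|^2-|B_{nm}|^2\big)=1\ \text{ for each }m,\qquad
\sum_m\big(|A_{nm}|^2-|B_{nm}|^2\big)=1\ \text{ for each }n.
\end{equation}

The next two propositions are proved in Sections \ref{sec:HS} and \ref{sec:avg}. We write $K_{nm}=\max(\jb n,\jb m)$.

\begin{proposition}\label{prop:HS}
If $0<\eps<\min(\frac14,2\alpha)$, then
\begin{equation}\label{HS}
\E\sum_{n,m}K_{nm}^\eps\Big(\frac{(\jb n-\jb m)^2}{K_{nm}^2}|A_{nm}|^2+|B_{nm}|^2\Big)\le C.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:avg}
Let $0<\delta<1$, and let $\F_n$ be the $\sigma$-algebra generated by the $a_m(0)$ with $\jb m<\jb n^{1-\delta}$. For every $p>0$,
\[
\E\big|\E[a_n(t)\mid\F_n]\big|^2\le C_{p,\delta}\jb n^{-p}.
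\]
\end{proposition}

\paragraph{Finishing the proof of Theorem \ref{thm:entropy}.}
Fix $\eps$ as in Proposition \ref{prop:HS} and set $\delta=\eps/(2s+1)$. Since $\eps<2\alpha\le2s+1$, we have $0<\delta<1$. Let $r_{nm}=\lambda_n/\lambda_m$, and let $\chi_{nm}$ be the indicator of $\jb m\ge\jb n^{1-\delta}$. The Poincar\'e inequality \eqref{poinc} below, applied conditionally on $\F_n$, gives
\begin{equation}\label{condP}
\lambda_n\E|a_n(t)|^2\le\lambda_n\E\big|\E[a_n(t)\mid\F_n]\big|^2+\E\sum_m\chi_{nm}r_{nm}\big(|A_{nm}|^2+|B_{nm}|^2\big).
\end{equation}
By Proposition \ref{prop:avg}, the first term on the right has a bounded sum over $n$. Since $\log r_{nm}=\log\lambda_n-\log\lambda_m$, the two identities \eqref{sympl} imply
\begin{equation}\label{cancel}
\sum_n1=\sum_{n,m}(1+\log r_{nm})\big(|A_{nm}|^2-|B_{nm}|^2\big).
\end{equation}
Sum \eqref{condP} over $n$ and subtract \eqref{cancel}. We find that \eqref{ent} is at most
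\begin{equation}\label{key}
C+\E\sum_{n,m}\Big[\big(\chi_{nm}r_{nm}-1-\log r_{nm}\big)|A_{nm}|^2+\big(\chi_{nm}r_{nm}+1+\log r_{nm}\big)|B_{nm}|^2\Big].
\end{equation}
We have $\chi_{nm}r_{nm}\le K_{nm}^\eps$ and $|\log r_{nm}|\lesssim K_{nm}^\eps$, so both coefficients are $O(K_{nm}^\eps)$. The coefficient of $|A_{nm}|^2$ is in fact at most $CK_{nm}^{\eps-2}(\jb n-\jb m)^2$, as three cases show.
\begin{itemize}
\item If $\chi_{nm}=0$, then $r_{nm}>1$ and the coefficient is negative.
\item If $\chi_{nm}=1$ and $\jb n/\jb m\in[\frac12,2]$, use $r-1-\log r=O((r-1)^2)$.
\item If $\jb n/\jb m\notin[\frac12,2]$, then $|\jb n-\jb m|\ge K_{nm}/2$.
\end{itemize}
By Proposition \ref{prop:HS}, \eqref{key} is therefore bounded uniformly in $L$.

It remains to let $L\to\infty$. Let $u$ and $u^L$ solve \eqref{NLW} and the full equation \eqref{gal} with the same datum $\xi\in\vec H^0$. Then
\[
\|\pi f(\pi u^L)-f(u)\|_{L^2}\lesssim\|u^L-u\|_{L^2}+\|(1-\pi)u\|_{L^2}+\|(1-\pi)f(u)\|_{L^2}.
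\]
Gronwall's lemma and dominated convergence give $\Phi^L_t\xi\to\Phi_t\xi$ in $\vec H^0$. Hence $(\Phi_t^L)_*\mu_s\to(\Phi_t)_*\mu_s$ weakly. Relative entropy is lower semicontinuous under weak convergence on a Polish space \cite[Lemma 1.4.3]{DE}, and the theorem follows. \qed

\paragraph{Finishing the proof of Theorem \ref{thm:main}.}
For each integer $R\ge1$, choose $f_R\in C_c^\infty(\R)$ with $f_R=f$ on $[-R,R]$. Let $\Psi^R_t$ be the global flow on $\vec H^0$ of $(\partial_t^2+\Lambda^2)u+f_R(u)=0$, and denote its solutions by $u^R$. The set
\[
\Omega_{t,R}=\{\xi:\ |u^R|\le R\text{ a.e. on }I_t\times\T^d\}
\]
is closed in $\vec H^0$, and $\Psi^R_t$ maps it onto $\Omega_{-t,R}$. A function bounded by $R$ solves the truncated equation if and only if it solves \eqref{NLW}. So bounded solutions are unique, $\Omega_t$ is the increasing union of the sets $\Omega_{t,R}$, and $\Phi_t=\Psi_t^R$ on $\Omega_{t,R}$. This part holds in every dimension.

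By Theorem \ref{thm:entropy} at times $t$ and $-t$, the bijection $\Psi^R_t$ and its inverse both preserve $\mu_s$-null sets. A Borel set $S\subset\Omega_t$ is the union of the sets $S\cap\Omega_{t,R}$. Therefore $\mu_s(S)=0$ if and only if $\mu_s(\Phi_tS)=0$, which is the asserted equivalence.

Finally, let $z$ solve $(\partial_t^2+\Lambda^2)z=0$ with datum $\xi$. By Lemma \ref{lem:gauss} below, almost surely there is an $R$ with $|z|\le R-1$ on $[-1,1]\times\T^d$. By Lemma \ref{lem:Linfty}, $|u^R-z|\le C|t|\,\|f_R\|_{L^\infty}$ on $I_t\times\T^d$ for $|t|\le1$. Hence $\xi\in\Omega_{t,R}$ for small $|t|$. \qed

\section{Basic estimates}
We write $X\lesssim Y$ if $X\le CY$, where $C$ may depend on $d,s,\cN,T$ and on auxiliary exponents. In Sections 2--4 we assume $d\le3$ and $\alpha>0$.

\subsection{The linear equation}
For $d\le3$ and $\tau\ge0$, the formulas of d'Alembert, Poisson and Kirchhoff show that $S_\tau=\sin(\tau|\nabla|)/|\nabla|$ is convolution with a positive measure of mass $\tau$.

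\begin{lemma}\label{lem:Linfty}
If $(\partial_t^2+\Lambda^2)y=F$ with zero initial data, then for $0\le\tau\le T$,
\[
\|y(\tau)\|_{L^\infty}\lesssim\int_0^\tau\|F(\tau')\|_{L^\infty}\,d\tau'.
\]
\end{lemma}
\begin{proof}
We have $y(\tau)=\int_0^\tau S_{\tau-\tau'}(F-y)(\tau')\,d\tau'$. Iterating this identity gives a series which converges in $L^\infty$ and obeys the stated bound.
\end{proof}

\subsection{Gaussian estimates}
Let $X$ be a smooth Lipschitz function of finitely many of the variables $a_m$. The real and imaginary parts of $a_m$ have variance $1/(2\lambda_m)$. So the Gaussian Poincar\'e inequality \cite[Chapter 1]{Bo} reads
\begin{equation}\label{poinc}
\E|X-\E X|^2\le\sum_m\lambda_m^{-1}\,\E\Big(\Big|\frac{\partial X}{\partial a_m}\Big|^2+\Big|\frac{\partial X}{\partial\overline{a_m}}\Big|^2\Big).
\end{equation}

\begin{lemma}\label{lem:gauss}
For $I\subset\Z^d$, let $z_I$ solve $(\partial_t^2+\Lambda^2)z_I=0$ with the random datum $\sum_{m\in I}a_me^{im\cdot x}$. For $0<\beta<\min(\alpha,1)$ and $1\le p<\infty$,
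\[
\sup_I\ \E\|z_I\|^p_{C^\beta([-T,T]\times\T^d)}<\infty .
\]
The same holds for $\Lambda^{-1}\partial_tz_I$.
\end{lemma}
\begin{proof}
Choose $\beta<\beta'<\min(\alpha,1)$. The centered Gaussian field $z_I$ has bounded variance. Its increment over a space-time distance $r$ has variance at most
\[
C\sum_m\jb m^{-2s-2}\min(1,r\jb m)^2\lesssim r^{2\beta'}.
\]
Kolmogorov's criterion gives the bound. The field $\Lambda^{-1}\partial_tz_I$ has the same law as $z_I$.
\end{proof}

\subsection{A counting estimate}
\begin{lemma}\label{lem:count}
Let $q\in\Z^d$, $\ell\in\Z$ and $K\ge1$. Then
\begin{align}
\sum_{m:\ \jb{m+q}+\jb m\in[\ell,\ell+1)}\frac1{\jb m\jb{m+q}}&\lesssim1,\label{count+}\\
\sum_{\substack{m:\ \jb{m+q}-\jb m\in[\ell,\ell+1)\\ \jb m,\,\jb{m+q}\le K}}\frac1{\jb m\jb{m+q}}&\lesssim\frac K{|q|}\qquad(q\ne0).\label{count-}
\end{align}
\end{lemma}
\begin{proof}
Since $\Z^d\subset\Z^3$, we may take $d=3$. For $q=0$, \eqref{count+} holds because a spherical shell of radius $O(\jb\ell)$ and bounded thickness contains $O(\jb\ell^2)$ lattice points.

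Let $q\neq0$. For $x$ in the unit cube centered at $m$, put $r_1=|x|$ and $r_2=|x+q|$. These differ from $\jb m$ and $\jb{m+q}$ by at most $2$, and $r_1r_2\le4\jb m\jb{m+q}$. In bipolar coordinates, the image of the measure $dx/(r_1r_2)$ under $x\mapsto(r_1,r_2)$ is
\[
\frac{2\pi}{|q|}\,\mathbf 1_{\{|r_1-r_2|\le|q|\le r_1+r_2\}}\,dr_1\,dr_2 .
\]
For \eqref{count+} we integrate over $\{|r_1+r_2-\ell|\le5,\ |r_1-r_2|\le|q|\}$, which has area $O(|q|)$. For \eqref{count-} we integrate over $\{|r_2-r_1-\ell|\le5,\ 0\le r_1\le3K\}$, which has area $O(K)$.
\end{proof}

\section{Hilbert--Schmidt estimate for the linearized flow}\label{sec:HS}
In this section we prove Proposition \ref{prop:HS}. Put $V=f'(\pi u)$, a bounded function, and
\begin{equation}\label{G}
G(\tau)=\tfrac12\Lambda^{-1/2}\pi V(\tau)\pi\Lambda^{-1/2},\qquad G_\pm(\tau)=e^{i\tau\Lambda}G(\tau)e^{\mp i\tau\Lambda}.
\end{equation}
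The linearization of \eqref{gal} is $\partial_\tau h=-i\Lambda h-iG(h+\bar h)$. For $b=e^{i\tau\Lambda}h$ it becomes
\begin{equation}\label{lin}
\partial_\tau b=\cG(\tau)b:=-i\big(G_+b+G_-\bar b\big).
\end{equation}
Its solution operator at time $t$ is the real-linear map
\begin{equation}\label{dyson}
I+\sum_{j\ge1}J_j,\qquad J_j=\int_{t>\tau_1>\dots>\tau_j>0}\cG(\tau_1)\cdots\cG(\tau_j)\,d\tau_1\cdots d\tau_j .
\end{equation}
Write $(J_jh)_n=\sum_m(A^j_{nm}h_m+B^j_{nm}\overline{h_m})$. Then
\[
e^{it\jb n}A_{nm}=\mathbf 1_{n=m}+\sum_{j\ge1}A^j_{nm},\qquad e^{it\jb n}B_{nm}=\sum_{j\ge1}B^j_{nm}.
\]
The term $\mathbf 1_{n=m}$ does not contribute to \eqref{HS}. We estimate the terms $j\ge2$ and $j=1$ separately.

\begin{lemma}\label{lem:high}
For $0<\eps<\frac14$ and every initial datum,
\[
\sum_{n,m}K_{nm}^\eps\Big(\Big|\sum_{j\ge2}A^j_{nm}\Big|^2+\Big|\sum_{j\ge2}B^j_{nm}\Big|^2\Big)\lesssim1 .
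\]
\end{lemma}
\begin{proof}
Regard the phase space as a real Hilbert space, and let $\mathfrak S_p$ be its Schatten classes. Put $\gamma=\eps/2<\frac18$. Since $4-8\gamma>3\ge d$,
\[
\|\Lambda^{\gamma-1/2}\|_{\mathfrak S_8}^8\le2\sum_{n\in\Z^d}\jb n^{-4+8\gamma}<\infty .
\]
The operator $\Lambda^\gamma\cG(\tau)\Lambda^\gamma$ is a product of two copies of $\Lambda^{\gamma-1/2}$ and of uniformly bounded operators. By H\"older's inequality for Schatten norms, it is bounded in $\mathfrak S_4$. Since $\|\Lambda^{-2\gamma}\|\le1$, a second application gives
\[
\|\Lambda^\gamma J_j\Lambda^\gamma\|_{\mathfrak S_2}\le(CT)^j/j!\qquad(j\ge2).
\]
Now sum over $j$. A real-linear map with matrices $(A',B')$ has squared $\mathfrak S_2$ norm $2\sum(|A'_{nm}|^2+|B'_{nm}|^2)$, and $K_{nm}^\eps\le\jb n^{2\gamma}\jb m^{2\gamma}$. The lemma follows.
\end{proof}

For $j=1$ we use the oscillation in time and a small amount of regularity of $V$. Let $W=\mathbf 1_{[0,t]}(\tau)V(\tau,x)$, and set
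\[
\widetilde W(\eta,q)=\int_\R\int_{\T^d}e^{i\eta\tau-iq\cdot x}\,W\,dx\,d\tau,\qquad c(\ell,q)=\sup_{\eta\in[\ell,\ell+1]}|\widetilde W(\eta,q)|^2 .
\]

\begin{lemma}\label{lem:W}
If $0<\eps<\min(1,2\alpha)$, then $\displaystyle\E\sum_{\ell\in\Z,\,q\in\Z^d}(1+|\ell|+|q|)^\eps c(\ell,q)\lesssim1$.
\end{lemma}
\begin{proof}
Choose $\eps/2<\beta<\min(\alpha,\frac12)$, and put $Q=1+\|\xi\|_{\vec H^\beta}$. Then $\E Q^2<\infty$. Since $\|\pi f(\pi u)\|_{H^{\beta-1}}\lesssim1+\|u\|_{L^2}$, Gronwall's lemma gives $\|\vec u(\tau)\|_{\vec H^\beta}\lesssim Q$ on $[0,T]$. Interpolating between $H^\beta$ and $H^{\beta-1}$, we obtain
\[
\|u(\tau)-u(\tau')\|_{L^2}\lesssim Q|\tau-\tau'|^\beta,\qquad\|u(\tau,\cdot+y)-u(\tau)\|_{L^2}\lesssim Q|y|^\beta .
\]
The function $f'$ is bounded and Lipschitz. So for every space-time shift $Y$ with $|Y|\le1$,
\[
\|W(\cdot+Y)-W\|_{L^2(\R\times\T^d)}\lesssim Q|Y|^\beta+|Y|^{1/2},
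\]
where the last term comes from the endpoints of $[0,t]$. The same bound holds for $\tau W$. Thus $W$ and $\tau W$ have norm $O(Q)$ in $H^{\eps/2}(\R\times\T^d)$. Finally,
\[
c(\ell,q)\lesssim\int_\ell^{\ell+1}\big(|\widetilde W(\eta,q)|^2+|\partial_\eta\widetilde W(\eta,q)|^2\big)\,d\eta,
\]
and $\partial_\eta\widetilde W$ is the transform of $i\tau W$. Plancherel's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:HS}]
By Lemma \ref{lem:high}, only $J_1$ remains to be estimated. From \eqref{G} and \eqref{lin},
\[
|A^1_{nm}|^2\le\frac{|\widetilde W(\jb n-\jb m,\,n-m)|^2}{4\jb n\jb m},\qquad
|B^1_{nm}|^2\le\frac{|\widetilde W(\jb n+\jb m,\,n+m)|^2}{4\jb n\jb m}.
\]
For $B^1$, group the terms according to $q=n+m$ and the integer part $\ell$ of $\jb n+\jb m$. Then $K_{nm}\le\ell+1$, and \eqref{count+}, with $m$ replaced by $-m$, gives
\[
\sum_{n,m}K_{nm}^\eps|B^1_{nm}|^2\lesssim\sum_{\ell,q}(1+|\ell|)^\eps c(\ell,q).
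\]
For $A^1$, group the terms according to $q=n-m\ne0$, the integer part $\ell$ of $\jb n-\jb m$, and the dyadic number $K$ with $K/2<K_{nm}\le K$. We have $|\jb n-\jb m|\le|q|\le2K$, so \eqref{count-} gives
\[
\sum_{n,m}K_{nm}^{\eps-2}(\jb n-\jb m)^2|A^1_{nm}|^2\lesssim\sum_{\ell,\,q\ne0}c(\ell,q)\sum_{K\ge|q|/2}K^{\eps-2}|q|^2\frac K{|q|}\lesssim\sum_{\ell,q}|q|^\eps c(\ell,q).
\]
Both right-hand sides have bounded expectation by Lemma \ref{lem:W}.
\end{proof}

\section{Averaging over the high frequencies}\label{sec:avg}
Proposition \ref{prop:avg} rests on the following observation. Once the initial modes above a frequency $M$ are averaged out, the solution is smooth at scale $1/M$, however rough those modes are.

\begin{proof}[Proof of Proposition \ref{prop:avg}]
For $n=0$ the claim follows from $\|\vec u(t)\|_{\vec H^0}\lesssim1+\|\xi\|_{\vec H^0}$. Fix $n\ne0$, and let $M=\jb n^{1-\delta}$ and $e=n/|n|$. Split $a(0)=a^\flat+a^\sharp$, where $a^\flat$ contains the modes with $\jb m<M$. Let $z$ be the solution of $(\partial_t^2+\Lambda^2)z=0$ with datum $a^\flat$, and put
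\[
Z=1+\|z\|_{L^\infty([0,T]\times\T^d)}.
\]
By Lemma \ref{lem:gauss}, all moments of $Z$ are bounded uniformly in $n$ and $L$.

For $r\in\R$, let $u_r$ solve \eqref{gal} with datum $a^\flat(\cdot+re)+a^\sharp$. Only the low frequencies are translated. We claim that for every $j\ge1$,
\begin{equation}\label{derivs}
\|\partial_r^ju_r\|_{L^\infty([0,T]\times\T^d)}+\|\partial_r^jf(\pi u_r)\|_{L^\infty([0,T]\times\T^d)}\le C_j(MZ)^j .
\end{equation}
Indeed, let $z_j=\partial_r^j\,z(\tau,x+re)$. Bernstein's inequality gives $|z_j|\lesssim M^jZ$. The difference $\partial_r^ju_r-z_j$ has zero initial data, and
\[
(\partial_t^2+\Lambda^2)(\partial_r^ju_r-z_j)=-\pi\,\partial_r^jf(\pi u_r),\qquad
\partial_r^jf(\pi u_r)=f'(\pi u_r)\,\pi\partial_r^ju_r+P_j .
\]
Here $P_1=0$, and in general $P_j$ is a finite sum of terms
\[
f^{(\nu)}(\pi u_r)\prod_{i=1}^\nu\pi\partial_r^{j_i}u_r,\qquad \nu\ge2,\quad j_i\ge1,\quad j_1+\dots+j_\nu=j.
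\]
By induction on $j$, $|P_j|\le C_j(MZ)^j$. Lemma \ref{lem:Linfty} and Gronwall's lemma then give \eqref{derivs}.

Now let $F(\tau,x)=\E[f(\pi u(\tau,x))\mid\F_n]$, which is an average over $a^\sharp$. Equation \eqref{gal} commutes with translations, and $a^\sharp(\cdot+re)$ has the same law as $a^\sharp$. Therefore
\[
F(\tau,x+re)=\E[f(\pi u_r(\tau,x))\mid\F_n].
\]
By \eqref{derivs}, $|(e\cdot\nabla)^jF|\le C_j(MZ)^j$. It follows that
\[
|\widehat F(\tau,n)|\le C_j(MZ/|n|)^j\lesssim_j\jb n^{-\delta j}Z^j .
\]
The variable $a_n(0)$ is centered and independent of $\F_n$, so Duhamel's formula gives
\[
\E[a_n(t)\mid\F_n]=-\frac{i\rho(n/L)}{\sqrt{2\jb n}}\int_0^te^{-i(t-\tau)\jb n}\widehat F(\tau,n)\,d\tau .
\]
Taking $j$ large proves the proposition.
\end{proof}

\section{Dimensions four and higher}
In this section $d\ge4$ and $s>d$, so that $\alpha>\frac d2+1$. We take $t>0$. We prove Theorem \ref{thm:singular} by exhibiting an almost sure property of $\Phi_t\xi$ that fails for $\xi$: the imbalance between kinetic and potential energy at high frequencies determines $\int f'(u(t))\,dx$.

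Fix an even function $\varphi\in C_c^\infty(\{1<|x|<2\})$ with $\varphi\ge0$ and $\varphi\not\equiv0$. For large $N$, put
\[
D_N(\tau)=\sum_n\varphi(n/N)\jb n^{-2}e^{-2i\tau\jb n},
\]
so that $D_N(0)$ is comparable to $N^{d-2}$. Define
\begin{align*}
X_N(u,v)&=\frac1{D_N(0)}\sum_n\varphi(n/N)\jb n^{2s}\big(|\widehat v(n)|^2-\jb n^2|\widehat u(n)|^2\big)\\
&=-\frac2{D_N(0)}\re\sum_n\varphi(n/N)\lambda_na_na_{-n}.
\end{align*}

\begin{lemma}\label{lem:weyl}
For $\tau\ne0$, we have $D_N(\tau)/D_N(0)\to0$ as $N\to\infty$.
\end{lemma}
\begin{proof}
It suffices to show that $N^{-d}\sum_n\psi(n/N)e^{-2i\tau\jb n}\to0$ for every $\psi\in C_c^\infty(\R^d\setminus\{0\})$. The function $\theta(x)=e^{-2i\tau x_1/|x|}-1$ vanishes on a relatively closed null subset of $\R^d\setminus\{0\}$. After removing from $\psi$ a piece of arbitrarily small $L^1$ norm, we may assume that $\psi/\theta$ is smooth. For $|n|$ comparable to $N$,
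\[
\theta(n/N)e^{-2i\tau\jb n}=e^{-2i\tau\jb{n+e_1}}-e^{-2i\tau\jb n}+O(N^{-1}).
\]
Summation by parts now bounds the sum by $O(N^{d-1})$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $\delta>0$ be sufficiently small in terms of $s$, and let $M=N^{1-\delta}$. Let $V$ be a deterministic real function with $\|V\|_{C^1([0,t]\times\T^d)}\le R$. Let $y$ solve $(\partial_t^2+\Lambda^2+V)y=0$, with the part of \eqref{series} at frequencies $M\le\jb m<N^3$ as initial datum. Then, as $N\to\infty$ and uniformly in $V$,
\[
\E X_N(\vec y(t))=\int_{\T^d}V(t,x)\,dx+o(1),\qquad\Var X_N(\vec y(t))\le C(R,t).
\]
\end{lemma}
\begin{proof}
Constants in this proof depend on $R$ and $t$, and $\|\cdot\|$ is the operator norm on $L^2$. Let $a(\tau)$ be the complex coordinate of $\vec y(\tau)$. Then $b=e^{i\tau\Lambda}a$ solves \eqref{lin} with $\pi=I$. Write
\[
b(t)=\mathsf A\,b(0)+\mathsf B\,\overline{b(0)},
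\]
with $\mathsf A,\mathsf B$ complex-linear, and expand these operators using \eqref{dyson}.

\emph{Step 1: operator bounds.} Multiplication by $V$ is bounded on $H^\sigma$ for $|\sigma|\le1$. Hence
\begin{equation}\label{Gb}
\|\Lambda^{1/2}G\Lambda^{1/2}\|+\|\Lambda^{3/2}G\Lambda^{-1/2}\|+\|\Lambda^{-1/2}G\Lambda^{3/2}\|\lesssim1,
\end{equation}
and the same holds for $G_\pm$ and their complex conjugates. Put
\[
Y(\tau)=\int_0^\tau G_-(\tau')\,d\tau',\qquad\Gamma(\tau)=\int_0^\infty e^{-r\Lambda}G(\tau)e^{-r\Lambda}\,dr .
\]
Since $\int_0^\infty\|\Lambda^{1/2}e^{-r\Lambda}h\|_{L^2}^2\,dr=\frac12\|h\|_{L^2}^2$, the Cauchy--Schwarz inequality shows that $\Lambda\Gamma\Lambda$ and $\Lambda(\partial_\tau\Gamma)\Lambda$ are bounded. Also $\Lambda\Gamma+\Gamma\Lambda=G$, so
\[
\partial_\tau\big(e^{i\tau\Lambda}\Gamma e^{i\tau\Lambda}\big)=iG_-+e^{i\tau\Lambda}(\partial_\tau\Gamma)e^{i\tau\Lambda}.
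\]
Integrating in $\tau$ gives $\|\Lambda Y\Lambda\|\lesssim1$.

Let $\Pi$ be the projection onto frequencies $\jb m\ge M$. The first-order term of $\mathsf B$ is $-iY(t)$. Its second-order term is
\[
-\int_0^tG_+(\tau)Y(\tau)\,d\tau+\int_0^t\big(Y(t)-Y(\tau)\big)\overline{G_+(\tau)}\,d\tau .
\]
By \eqref{Gb} and the bound on $Y$, this term has norm $O(M^{-5/2})$ when composed with $\Pi$ on both sides. For $j\ge3$, \eqref{Gb} gives $\|\Lambda^{3/2}J_j\Lambda^{3/2}\|\le C^j/j!$. For $j\ge1$, it gives $\|\Lambda^{1/2}J_j\Lambda^{1/2}\|\le C^j/j!$. Consequently
\begin{equation}\label{ABb}
\|\Pi(\mathsf A-I)\Pi\|\lesssim M^{-1},\qquad\|\Pi\mathsf B\Pi\|\lesssim M^{-2},\qquad\|\Pi(\mathsf B+iY(t))\Pi\|\lesssim M^{-5/2}.
\end{equation}
We take $\delta$ so small that $M^{-5/2}+(N/M)^{2s+1}M^{-3}=o(N^{-2})$.

\emph{Step 2: the variance.} By \eqref{ABb}, the vector $(\lambda_n^{1/2}a_n(t))_{N\le|n|\le2N}$ is the image of a standard Gaussian vector under a real-linear map of norm at most $1+C(N/M)^{s+1/2}M^{-1}\lesssim1$. The quantity $X_N$ is a quadratic form in these $O(N^d)$ variables, of operator norm $O(N^{2-d})$. Its variance is therefore $O(N^{4-d})$, which is bounded because $d\ge4$.

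\emph{Step 3: the mean.} Let $\mathsf A_{nm},\mathsf B_{nm}$ be the matrix entries in the Fourier basis. For $N\le|n|\le2N$,
\[
\E[b_n(t)b_{-n}(t)]=\sum_{M\le\jb m<N^3}\lambda_m^{-1}\big(\mathsf A_{nm}\mathsf B_{-n,-m}+\mathsf B_{n,-m}\mathsf A_{-n,m}\big).
\]
Replacing $\mathsf A$ by $I$ causes an error $O(M^{-2s-1}M^{-3})$, by \eqref{ABb} and the Cauchy--Schwarz inequality. The main term is $\lambda_n^{-1}(\mathsf B_{nn}+\mathsf B_{-n,-n})$. With $V_0(\tau)=\int V(\tau,x)\,dx$, we have
\[
Y(t)_{nn}=\frac1{2\jb n}\int_0^te^{2i\tau\jb n}V_0(\tau)\,d\tau .
\]
Using the last bound in \eqref{ABb}, we obtain
\[
\lambda_n\E[a_n(t)a_{-n}(t)]=-\frac i{\jb n}\int_0^te^{-2i(t-\tau)\jb n}V_0(\tau)\,d\tau+o(N^{-2}).
\]
Integrate by parts in $\tau$ and sum over $n$. This gives
\[
\E X_N(\vec y(t))=V_0(t)-\re\Big(V_0(0)\frac{D_N(t)}{D_N(0)}+\int_0^tV_0'(\tau)\frac{D_N(t-\tau)}{D_N(0)}\,d\tau\Big)+o(1).
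\]
Since $|V_0|,|V_0'|\le R$ and $|D_N|\le D_N(0)$, Lemma \ref{lem:weyl} and dominated convergence finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Because $\alpha>\frac d2+1\ge3$, we can choose $\sigma\in(\frac d2+1,\alpha)$ close to $\alpha$, and $\delta\le\frac14$ as in Lemma \ref{lem:linear}, so that
\begin{equation}\label{kappa}
\kappa:=\min\big((1-\delta)(2\sigma-\tfrac d2),\,3\sigma-3\big)>2\alpha+1-\sigma .
\end{equation}
We use the classical local theory in $\vec H^\sigma$. It follows from the algebra property of $H^\sigma$ and the tame estimate $\|f(u)\|_{H^{\sigma'}}\le C(\|u\|_{L^\infty})(1+\|u\|_{H^{\sigma'}})$. It says that $\Omega_t\cap\vec H^\sigma$ is open in $\vec H^\sigma$, that the solution map is continuous from this set to $C([0,t];\vec H^\sigma)$, and that for $\sigma'\ge\sigma$,
\begin{equation}\label{persist}
\|\vec u\|_{C([0,t];\vec H^{\sigma'})}\le C\big(\|u\|_{L^\infty([0,t]\times\T^d)}\big)\big(1+\|\xi\|_{\vec H^{\sigma'}}\big).
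\end{equation}

\emph{Step 1: a law of large numbers.} Let $N_j=2^{4^j}$ and $M_j=N_j^{1-\delta}$, so that $M_{j+1}\ge N_j^3$. Let $\xi_j$ be the part of $\xi$ at frequencies $\jb m<M_j$, and let $u_j$ solve \eqref{NLW} with datum $\xi_j$. Fix an integer $R$. Put $V_j=f'(u_j)$ if $\xi_j\in\Omega_t$ and $\|f'(u_j)\|_{C^1([0,t]\times\T^d)}\le R$, and put $V_j=0$ otherwise. Let $y_j$ be the solution in Lemma \ref{lem:linear} with $N=N_j$ and $V=V_j$.

The potential $V_j$ is a function of $\xi_j$, the datum of $y_j$ is independent of $\xi_j$, and $y_j$ is a function of $\xi_{j+1}$. By Lemma \ref{lem:linear}, $X_{N_j}(\vec y_j(t))-\int V_j(t)\,dx$ is a martingale difference of bounded variance, plus an error $o(1)$. The strong law for martingales gives, almost surely and for every integer $R$,
\begin{equation}\label{LLN}
\lim_{J\to\infty}\frac1J\sum_{j\le J}\Big(X_{N_j}(\vec y_j(t))-\int V_j(t)\,dx\Big)=0 .
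\end{equation}
Here the sums start at an index large enough for $X_{N_j}$ to be defined. The variables $X_{N_j}(\xi)$ are independent and centered, with bounded variance. So we also have, almost surely,
\begin{equation}\label{LLN0}
\lim_{J\to\infty}\frac1J\sum_{j\le J}X_{N_j}(\xi)=0 .
\end{equation}

\emph{Step 2: comparison with the nonlinear flow.} Fix $\xi\in\Omega_t\cap\vec H^\sigma$ for which \eqref{LLN} holds. Constants may now depend on $\xi$. We have $\vec u_j\to\vec u$ in $C([0,t];\vec H^\sigma)$, and hence $f'(u_j)\to f'(u)$ in $C^1$. Take $R>\|f'(u)\|_{C^1}$, so that $V_j=f'(u_j)$ for large $j$. Write $N=N_j$ and $M=M_j$.

Gronwall's lemma gives $\|u-u_j\|_{L^2}\lesssim M^{-\sigma}$ on $[0,t]$. By Sobolev embedding and interpolation with $H^\sigma$,
\[
\|u-u_j\|_{L^4}^2\lesssim\|u-u_j\|_{H^{d/4}}^2\lesssim M^{d/2-2\sigma}.
\]
The function $w=u-u_j-y_j$ satisfies
\[
|(\partial_t^2+\Lambda^2+V_j)w|=|f(u)-f(u_j)-f'(u_j)(u-u_j)|\lesssim|u-u_j|^2,
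\]
and its datum has $\vec H^1$ norm $O(N^{3-3\sigma})$. The energy inequality gives $\|\vec w(t)\|_{\vec H^1}\lesssim N^{-\kappa}$.

By \eqref{persist}, $\|\vec u_j(t)\|_{\vec H^{\sigma+p}}\lesssim_pM^p$ for every $p\ge0$. So the part of $\vec u_j(t)$ at frequencies $|n|\ge N$ is smaller in $\vec H^1$ than any negative power of $N$. Thus, at frequencies $N\le|n|\le2N$, the difference $\vec u(t)-\vec y_j(t)$ has $\vec H^1$ norm $O(N^{-\kappa})$, while $\vec u(t)$ has $\vec H^1$ norm $O(N^{1-\sigma})$. The quadratic form $X_N$ involves only these frequencies, and has norm $O(N^{2s+2-d})=O(N^{2\alpha})$ on $\vec H^1$. By \eqref{kappa},
\[
|X_N(\vec u(t))-X_N(\vec y_j(t))|\lesssim N^{2\alpha-\kappa+1-\sigma}\longrightarrow0 .
\]

\emph{Step 3: conclusion.} By \eqref{LLN} and Step 2, for almost every $\xi\in\Omega_t$ the point $\Phi_t\xi$ lies in the Borel set
\[
\mathcal S=\Big\{(u,v)\in\vec H^\sigma:\ \lim_{J\to\infty}\frac1J\sum_{j\le J}X_{N_j}(u,v)=\int f'(u)\,dx\Big\}.
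\]
By \eqref{LLN0}, $\mu_s(\mathcal S)=\mu_s\{\int f'(u)\,dx=0\}$. When the nonzero modes of $u$ are fixed, $\int f'(u)\,dx$ is a nonconstant polynomial in the Gaussian variable $\widehat u(0)$. Hence $\mu_s(\mathcal S)=0$.
\end{proof}

\appendix
\section{Global bounds for the defocusing equation}
Here we prove Theorem \ref{thm:global}. By Theorem \ref{thm:main}, it suffices to show that $\mu_s(\Omega_t)=1$ for $t>0$. The energy bounds below are those of Burq--Tzvetkov \cite{BT} for $k=3$ and of Oh--Pocovnicu \cite{OP1} and Sun--Xia \cite{SX} for higher powers. We include them because we need solutions that are bounded.

Put $\theta=2/(k-1)$. In each case of the theorem we can choose $\beta$ with $1-\theta<\beta<\min(\alpha,1)$. Let $z$ solve $(\partial_t^2+\Lambda^2)z=0$ with datum $\xi$. By Lemma \ref{lem:gauss}, we may assume that $z$ and $\Lambda^{-1}\partial_tz$ are $C^\beta$ on compact time intervals. Suppose that $T_*=\sup\{t:\xi\in\Omega_t\}$ is finite. Constants may depend on $\xi$ and $T_*$.

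It is enough to show that $u$ is bounded on $[0,T_*)\times\T^d$. Indeed, in that case $u=u^R$ there for all large $R$, in the notation of Section \ref{sec:outline}. By Lemma \ref{lem:Linfty}, for $0<\tau\le1$,
\[
\|u^R(T_*+\tau)\|_{L^\infty}\le C+C\tau\|f_R\|_{L^\infty},
\]
with $C$ independent of $R$. Taking $R$ large and then $\tau$ small contradicts the definition of $T_*$.

The function $w=u-z$ has zero initial data and satisfies
\[
(\partial_t^2-\Delta)w=z-u^k,\qquad\vec w\in C([0,T_*);\vec H^1).
\]

\paragraph{The energy bound.}
Let $\cE_0=1+\frac12\|\vec w\|_{\vec H^1}^2$. For $k=3$, put $\cE=\cE_0+\frac14\int w^4$. Since $|u^3-w^3|\lesssim1+w^2$,
\[
\cE'=\int\partial_tw\,(u+w^3-u^3)\lesssim\cE .
\]
For $k\ge5$, put $\cE=\cE_0+\frac1{k+1}\int u^{k+1}$. Then
\begin{equation}\label{Eprime}
\cE'=\int u\,\partial_tw+\int u^k\,\partial_tz .
\end{equation}
Let $\delta_yF=F(\cdot+y)-F$ for $|y|\le1$, and let $U=1+|u|+|u(\cdot+y)|$. Since $|\delta_yw|\lesssim U$,
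\[
|\delta_y(u^k)|\lesssim|y|^\beta U^{k-1}+U^{k-\theta}|\delta_yw|^\theta .
\]
We have $\beta>1-\theta\ge\theta$ and $\frac\theta2+\frac{k-\theta}{k+1}=1$. So H\"older's inequality gives $\|\delta_y(u^k)\|_{L^1}\lesssim|y|^\theta\cE$, and therefore $\|u^k\|_{B^\theta_{1,\infty}}\lesssim\cE$. On the other hand, $\partial_tz$ is bounded in $B^{\beta-1}_{\infty,\infty}\subset B^{-\theta}_{\infty,1}$. By duality, $\cE'\lesssim\cE$ again.

To justify \eqref{Eprime}, replace $z$ by a spatial mollification $z_\eps$ in the potential term of $\cE$. The estimates above are uniform in $\eps$. The additional term $\int\partial_tw\,((w+z_\eps)^k-u^k)$ tends to zero uniformly on compact subintervals of $[0,T_*)$.

In all cases, Gronwall's lemma shows that $\vec w$ is bounded in $\vec H^1$ on $[0,T_*)$. We now pass to a uniform bound, using
\begin{equation}\label{wD}
w(\tau)=\int_0^\tau S_{\tau-\tau'}(z-u^k)(\tau')\,d\tau' .
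\end{equation}

\paragraph{The case $d=2$.}
The kernel $(2\pi)^{-1}(\tau^2-|x|^2)_+^{-1/2}$ of $S_\tau$ is bounded in $L^{3/2}(\R^2)$ for $\tau\le T_*$. So $S_\tau:L^3(\T^2)\to L^\infty(\T^2)$ is uniformly bounded. Since $H^1\subset L^{3k}$, \eqref{wD} shows that $w$ is bounded.

\paragraph{The case $d=3$, $k=3$.}
Kirchhoff's formula and the divergence theorem give, for $F\ge0$,
\[
S_\tau F(x)\lesssim\tau^{-2}\int_{B(x,\tau)}F+\tau^{-1}\int_{B(x,\tau)}|\nabla F| .
\]
Take $F=|w|^3$. By H\"older's inequality,
\[
\|S_\tau|w|^3\|_{L^\infty}\lesssim\|w\|_{L^\infty}\big(\|w\|_{L^6}^2+\|w\|_{L^6}\|\nabla w\|_{L^2}\big)\lesssim\|w\|_{L^\infty}.
\]
Since $S_\tau$ is positive and $|z-u^3|\lesssim1+|w|^3$, \eqref{wD} and Gronwall's lemma show that $w$ is bounded.

\paragraph{The case $d=3$, $k=5$.}
We use a theorem of Oh and Pocovnicu \cite[Theorem 1.1 and the remark on uniqueness following it]{OP2}. It states that, for the Gaussian Fourier randomization of a pair in $\vec H^\sigma(\T^3)$ with $\frac12<\sigma<1$, the defocusing quintic equation almost surely has a global solution which is the sum of the free wave and a function in $C(\R;H^1)\cap L^5_{\rm loc}L^{10}$. This applies to \eqref{series}, because $\alpha>\frac12$. The free wave differs from $z$ by a locally bounded function, so this solution $\tilde u$ lies in $L^5_{\rm loc}L^{10}$.

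We also use the Strichartz estimate on bounded intervals $I=[\tau_0,\tau_1]$, which passes from $\R^3$ to $\T^3$ by finite speed of propagation (see \cite[Theorem 2.6]{Tao}):
\[
\|\vec h\|_{L^\infty_I\vec H^1}+\|h\|_{L^5_IL^{10}}\lesssim\|\vec h(\tau_0)\|_{\vec H^1}+\|(\partial_t^2-\Delta)h\|_{L^1_IL^2}.
\]
Applied to $u-\tilde u$ on short intervals, it shows that $u=\tilde u$ on $[0,T_*)$. Thus $u\in L^5([0,T_*);L^{10})$. Applied to $h=\delta_yw$, it gives
\[
\|\vec h\|_{L^\infty_I\vec H^1}+\|h\|_{L^5_IL^{10}}\lesssim\|\vec h(\tau_0)\|_{\vec H^1}+|y|^\beta+\|u\|^4_{L^5_IL^{10}}\big(\|h\|_{L^5_IL^{10}}+|y|^\beta\big).
\]
Divide $[0,T_*)$ into finitely many intervals on which $\|u\|_{L^5L^{10}}$ is small. We obtain $\|\delta_yw\|_{H^1}\lesssim|y|^\beta$ on $[0,T_*)$. Hence $w$ is bounded in $B^{1+\beta}_{2,\infty}(\T^3)$, which embeds in $L^\infty$ because $\beta>\frac12$. This completes the proof of Theorem \ref{thm:global}. \qed

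\end{document}
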